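\documentclass{article}
\usepackage{amsmath,amssymb}
\begin{document}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\B{{\cal B}}
\def\G{{\cal G}}
\def\M{{\cal M}}
\def\Im{\mathop{\rm Im}}

\title{\Large On realization of rational cohomology rings\\ by symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf 1. Introduction and main results}
\end{center}

The rational cohomology ring of a closed connected symplectic manifold
satisfies Poincar\'e duality and contains a class of degree two with
nonzero top power. K\"ahler manifolds have further properties, such as the
Hard Lefschetz condition and formality (\cite{DGMS}). Starting with
Thurston's example (\cite{Thurston}), these were shown one after another
to fail for symplectic manifolds. In the simply connected case the Hard
Lefschetz condition was disproved by McDuff (\cite{McDuff}), and formality
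by Babenko and Taimanov (\cite{BT}) and, in dimension eight, by Fern\'andez
and Mu\~noz (\cite{FM}). Cavalcanti showed that the first property does not
imply the second (\cite{Cavalcanti}).

Behind these examples stands the realization problem (\cite{LO,TO}): which
rings, and which minimal models, belong to closed symplectic manifolds? It
is the rational version of Thurston's conjecture that a closed almost
complex manifold with a degree two class of nonzero top power is
symplectic. That conjecture is false in dimension four and open in higher
dimensions.

The general constructions in the literature prescribe only a part of the
topology. Gompf realized every finitely presented group (\cite{Gompf}).
Fine and Panov showed that every closed oriented manifold of even dimension
is dominated by a symplectic one (\cite{FP}). Hence its cohomology ring
embeds into that of a symplectic manifold, but the remaining cohomology is
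not controlled. Eliashberg and Murphy obtained symplectic forms on many
connected sums at the price of one singular point (\cite{EM}).

The two obvious conditions on the ring are not sufficient. By a congruence
of Hirzebruch, the Euler characteristic and the signature of an almost
complex $4m$-manifold satisfy $\chi \equiv (-1)^m \sigma$ modulo $4$ (see
\cite{Milivojevic}), and this excludes the ring of $\C P^4 \# \C P^4$. We
prove that the two conditions become sufficient after multiplication by a
two-dimensional torus. Let $\theta$ be a generator of $H^2(T^2;\Z)$.

\vskip3mm

{\bf Main theorem.}
{\sl Let $K$ be a connected finite complex whose rational cohomology ring
satisfies Poincar\'e duality in dimension $2n \geq 6$, and let
$a \in H^2(K;\Q)$ satisfy $a^n \neq 0$. Then there are a closed symplectic
manifold $(M,\omega)$ of dimension $2n+2$ and a map
$g: M \to K \times T^2$ such that
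$$
g^{\ast}: H^{\ast}(K \times T^2;\Q) \longrightarrow H^{\ast}(M;\Q)
$$
is an isomorphism and $[\omega] = g^{\ast}(a+\theta)$.}

\vskip3mm

The isomorphism holds in all degrees, including the middle one. No almost
complex structure is assumed, and $K$ need not be a manifold.

{\bf Corollary 1.}
{\sl Let $\M$ be a one-connected minimal algebra over $\Q$ whose cohomology
satisfies Poincar\'e duality in dimension $2n \geq 6$ and contains a class
of degree two with nonzero $n$-th power. Then $\M \otimes \Lambda(x,y)$,
where $x$ and $y$ are closed of degree one, is the minimal model of the
algebra of rational forms on a closed symplectic manifold.}

{\bf Corollary 2.}
{\sl Let $n \geq 3$, and let $b_0 = 1, b_1, \dots, b_{2n}$ be nonnegative
integers such that $b_i = b_{2n-i}$, all $b_{2j}$ are positive, and $b_n$
is even if $n$ is odd. Then $(1+t)^2 \sum b_i t^i$ is the Poincar\'e
polynomial of a closed symplectic manifold.}

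The manifold $M$ is the product of a circle and the mapping torus of the
symplectomorphism in the following theorem.

{\bf Theorem 1.}
{\sl For $K$ and $a$ as above there are a closed connected symplectic
$2n$-manifold $(V,\omega)$, a map $f: V \to K$ of nonzero degree with
$[\omega] = f^{\ast}a$, and a symplectomorphism $\Phi$ of $V$ such that
$f \circ \Phi$ is homotopic to $f$ and the subspace of $H^{\ast}(V;\Q)$
fixed by $\Phi$ equals $f^{\ast}H^{\ast}(K;\Q)$.}

The plan of the proof is this. By surgery and the Eliashberg--Murphy
theorem we build a symplectic manifold with overtwisted concave boundary
whose cohomology differs from that of $K$ only by a subspace spanned by
Lagrangian spheres (Section 5). Its boundary cannot be filled, but a
branched double cover of the boundary can, and {\sl the covering involution
extends to the filling}, although not as an involution (Section 3). We
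extend the branch locus to a symplectic hypersurface (Section 4) and fill
the double cover to get $V$. The extended involution, corrected by Dehn
twists, is $\Phi$ (Section 6).

Several devices are borrowed. Trading Lefschetz singularities for genus of
the base is familiar in dimension four (\cite{EKKOS}). Branched covers along
Donaldson hypersurfaces were used by Gompf (\cite{Gompf2}), and quantitative
transversality along a convex boundary by Giroux and Pardon (\cite{GP}).
Removing cohomology by a mapping torus is the mechanism of Thurston's
example and of knot surgery (\cite{FS}). Rational surgery goes back to
Sullivan (\cite{Sullivan}; see \cite{Milivojevic} for the almost complex
case).

We do not remove the torus, and so the following question remains open.

{\bf Problem.}
{\sl Is every closed simply connected almost complex manifold of dimension
$2n \geq 6$ with a class $a$ of degree two, $a^n \neq 0$, rationally
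homotopy equivalent to a closed symplectic manifold?}

\vskip5mm

\begin{center}
{\bf 2. Some facts on symplectic and almost complex manifolds}
\end{center}

Homology and cohomology are rational unless other coefficients are shown.

{\bf A) Cobordisms and caps.}

{\bf Proposition 1.} (\cite{EM}, Theorem 1.1) \
{\sl Let $W$ be a connected almost complex cobordism of dimension
$2n \geq 4$ between nonempty contact manifolds $\partial_-W$ and
$\partial_+W$. Assume that a component of $\partial_-W$ is overtwisted and,
if $n=2$, that a component of $\partial_+W$ is overtwisted too. Then $W$ is
a Liouville cobordism between these contact manifolds, in the given
homotopy class of almost complex structures relative to the boundary.}

Let $X$ be a compact symplectic manifold with concave boundary, and let
$\lambda$ be a Liouville form near $\partial X$ whose Liouville field points
inwards. We call $X$ {\sl prequantized} by a Hermitian line bundle $L$ if
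$L$ has a unitary connection of curvature $-2\pi i\omega$ which equals
$d - 2\pi i \lambda$ in a given trivialization near $\partial X$. After
adding a piece of the symplectization, the contact form on $\partial X$ may
be taken to be a constant multiple of any given contact form.

Let $(D,\omega_D)$ be a closed symplectic manifold of dimension $2n-2$ and
let $L \to D$ have Chern class $[\omega_D]$. The disc bundle $Q$ of $L$ has
a standard symplectic form with concave boundary, and $TQ = TD \oplus L$
(\cite{Biran}). It is prequantized by the pullback of $L$, trivialized off
$D$ by the tautological section. We call $Q$ the {\sl cap} over $D$. If $W$
is a Liouville cobordism with $\partial_+W = \partial Q$, then, after
rescaling $W$, the union $Q \cup W$ is prequantized by the extension of $L$
which is trivial over $W$.

For $n=2$ we include one more piece in the cap. Perform contact
$(+1)$-surgery on a Legendrian unknot with $tb=-3$ and rotation number $0$
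in a Darboux ball of $\partial Q$. The result is overtwisted, and there is a
Weinstein cobordism from it to $\partial Q$ (see \cite{DGS}). We attach this
cobordism to $Q$. Topologically this adds a $2$-handle along a contractible
circle, and both $c_1$ and $[\omega]$ vanish on the new homology class.

{\bf B) Approximately holomorphic sections.}

Let $L$ be a Hermitian line bundle of curvature $-2\pi i\omega$ over a
symplectic manifold, and fix a compatible almost complex structure $J$.
Sections of $L^k$ are measured in the metric $k\omega(\cdot,J\cdot)$. A
section $s$ is {\sl $\eta$-transverse along} a submanifold $Z$ at a point
of $Z$ if either $|s| \geq \eta$ there, or the real linear map
$\nabla s|_{TZ}$ has a right inverse of norm at most $1/\eta$.

{\bf Proposition 2.} (\cite{Donaldson,Mohsen}) \
{\sl Given a compact set $A$ in the interior and finitely many properly
embedded real submanifolds, there are $C,\eta>0$ and, for all large $k$,
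sections $s$ of $L^k$ supported near $A$ such that
$$
|s|, |\nabla s|, |\nabla^2 s| \leq C, \ \ \ \
|\bar\partial s|, |\nabla \bar\partial s| \leq Ck^{-1/2},
$$
and $s$ is $\eta$-transverse along each of the submanifolds at the points
of $A$.}

The case of the whole manifold is due to Donaldson and that of a real
submanifold to Mohsen. The section is a sum of cut-off Gaussian sections
centred near $A$, so the ambient manifold need not be closed. Several
submanifolds are treated successively by smaller and smaller perturbations.

{\bf C) Stable complex structures.}

The fibre of $SO(2n)/U(n) \to SO/U$ is $(2n-2)$-connected and has
$\pi_{2n-1} = \Z$. Obstruction theory gives the following (see
\cite{Thomas}).

{\bf Proposition 3.}
{\sl Let $W$ be a compact connected stably complex $2n$-manifold whose
stable structure is induced along $\partial W$ by an almost complex
structure. The latter extends, inducing the given stable structure, to the
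complement of a ball. The obstruction to extending it to $W$ is an integer
$d(W)$. A connected sum with a closed connected stably complex manifold $P$
adds $1 + (c_n[P] - \chi(P))/2$ to $d(W)$.}

For the stably framed manifolds $S^1 \times S^{2n-1}$,
$S^2 \times S^{2n-2}$ and $S^n \times S^n$ this increment equals $1$, $-1$
and $-(-1)^n$.

{\bf Lemma 1.}
{\sl For $n \geq 3$ there is a closed $(n-1)$-connected $2n$-manifold $P$,
with stable complex tangent bundle pulled back from $S^{2n}$, whose
increment is nonzero and has the sign $(-1)^n$.}

{\sl Proof.} For odd $n$ the group $\pi_{2n}(BSO)$ is finite. Hence $S^{2n}$
has a stable complex structure with $c_n<0$, and we take $P = S^{2n}$.

For $n=2m$ take a closed almost parallelizable $(n-1)$-connected manifold
with nonzero definite intersection form (\cite{KM}). The connected sum $P$
of two copies of it has a stable complex structure pulled back from
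$S^{2n}$, and $p_m = \pm 2c_n$. The coefficient of $p_m$ in the
$L$-polynomial is $2\zeta(2m)(2^{2m-1}-1)\pi^{-2m} < 1/2$. Therefore
$|c_n[P]| > |\sigma(P)| = \chi(P)-2$. Orient $P$ so that $c_n[P]>0$. The
lemma is proved.

{\bf D) Dehn twists.}

{\bf Proposition 4.}
{\sl Let $\Psi$ be a symplectomorphism of a closed symplectic $2n$-manifold
$V$ and let $S_1,\dots,S_m$ be Lagrangian spheres. There is a product $T$ of
Dehn twists along these spheres such that the classes of $H^n(V)$ fixed by
$T\Psi$ are exactly those which are fixed by $\Psi$ and vanish on all
$S_i$.}

{\sl Proof.} The twist $\tau$ along a sphere with Poincar\'e dual class $v$
acts by $\tau^{\ast}x = x \pm \langle x,v \rangle v$. Put $A = \Psi^{\ast}$
and suppose that $Ax_0 = x_0$ and $\langle x_0,v\rangle \neq 0$. If
$A\tau^{\ast}x = x$, then $\pm\langle x,v\rangle v = A^{-1}x - x$. The
right-hand side is orthogonal to $x_0$, so $\langle x,v\rangle = 0$ and
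$Ax=x$. Thus passing from $\Psi$ to $\tau\Psi$ replaces the fixed subspace
by its intersection with $v^{\perp}$. We repeat this until the fixed
subspace vanishes on all $S_i$, and the proposition follows.

\vskip5mm

\begin{center}
{\bf 3. An overtwisted manifold with a fillable double cover}
\end{center}

{\bf A) Fibrations with fibre $A_2$.}

Let $n \geq 2$ and consider the family of hypersurfaces
$$
w_1^2 + \dots + w_{n-1}^2 = x^3+px+q, \ \ \ (p,q) \in \C^2 .
$$
Its smooth fibre $F$ is the plumbing of two copies of $T^{\ast}S^{n-1}$.
The complement of the discriminant curve is aspherical, and its fundamental
group is the braid group $B_3$. The generators $\sigma_1,\sigma_2$ act on
$F$ by the Dehn twists along the two spheres (\cite{KS}). Put
$\Delta = \sigma_1\sigma_2\sigma_1$, so that
$\Delta\sigma_1 = \sigma_2\Delta$ and
$\delta = \Delta^2 = (\sigma_1\sigma_2)^3$ generates the centre.

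On the plane $H_{n-1}(F)$ the group $B_3$ acts through $SL_2(\Z)$ for even
$n$, and through the reflection representation of $S_3$ for odd $n$. In both
cases $\delta$ acts as $\pm 1$. For odd positive $i$ and $j$ the braid
$\sigma_1^i\sigma_2^{-j}$ has trace $2+ij$ in the first case and order three
in the second. Hence
\begin{equation}
\mbox{$\sigma_1^i\sigma_2^{-j}$ has no rational eigenvalue on $H_{n-1}(F)$.}
\label{eigen}
\end{equation}

Let $\Sigma$ be a compact connected oriented surface with boundary. Call a
map $u:\Sigma \to \C^2$ {\sl positive} if it meets the discriminant only at
smooth points of the latter, transversally, positively, and away from
$\partial\Sigma$. These points of $\Sigma$ are its {\sl nodes}. Up to
homotopy through positive maps fixed on $\partial\Sigma$, the map is
determined by its monodromy, taken up to isotopies of $\Sigma$ which move
the nodes. We use the following standard facts (\cite{Seidel}, Sections 15,
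16 and 19).

1) The pullback of the family by $u$ is an exact Lefschetz fibration,
trivial near $\partial F$. Adding a large Liouville form $\lambda_\Sigma$ of
the base to the fibrewise Liouville form $\lambda_F$ and rounding corners,
we obtain a Liouville domain $E(u)$.

2) Its boundary $Y(\Sigma)$ consists of $\partial F \times \Sigma$ and the
part over $\partial\Sigma$, and has the contact form
$\lambda_F+\lambda_\Sigma$. It depends only on $u|_{\partial\Sigma}$, and it
is defined for any map of $\partial\Sigma$ to the complement of the
discriminant. If $\Sigma$ is a disc, it is an open book with page $F$.

3) A homotopy of positive maps fixed on $\partial\Sigma$ gives an exact
symplectomorphism of the completions which is the identity at infinity.

4) If two nodes have the same half-twist as monodromy along an embedded arc
joining them, then the union of the two thimbles is represented by a
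Lagrangian sphere in the completion.

{\bf B) The example.}

Put $\gamma_1 = \sigma_1^3\Delta\sigma_1^{-3}$,
$\gamma_2 = \sigma_1^2\Delta\sigma_1^{-2}$ and $\gamma_3 = \Delta^{-1}$. Then
$\gamma_1^2=\gamma_2^2=\delta$, $\gamma_3^2 = \delta^{-1}$, and
\begin{equation}
\gamma_1\gamma_2 = \delta\,\sigma_1^3\sigma_2^{-1}\sigma_1^{-2}, \ \ \
\gamma_1\gamma_3 = \sigma_1^3\sigma_2^{-3}, \ \ \
\sigma_1\gamma_1\gamma_2\gamma_3 = \sigma_1^5\sigma_2^{-1}.
\label{braids}
\end{equation}

Let $(Y,\alpha)$ be the open book over the unit disc with monodromy
$\varphi = \sigma_1^5\sigma_2^{-1}$, and let $z$ be its projection to the
disc. Choose four interior points $z_0,\dots,z_3$ of the disc and put
$$
h = (z-z_1)(z-z_2)(z-z_3): Y \to \C, \ \ \
B = h^{-1}(0) = \partial F \times \{z_1,z_2,z_3\}.
$$
The equation $y^2=h$ defines a double cover $\Sigma$ of the disc, which is a
torus with one hole. It also defines a double cover $\widetilde Y$ of $Y$
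branched along $B$. We denote every covering involution by $\iota$. For
small $\varepsilon>0$ the form
\begin{equation}
\alpha + \varepsilon \Im(\bar y\,dy)
\label{contact}
\end{equation}
is an $\iota$-invariant contact form on $\widetilde Y$. It equals
$\lambda_F+\lambda_\Sigma$ for an $\iota$-invariant Liouville form on
$\Sigma$, so $\widetilde Y = Y(\Sigma)$. By Gray's theorem, enlarging
$\lambda_\Sigma$ changes the contact structure by an equivariant isotopy.

{\bf Proposition 5.}
{\sl 1) $Y$ is overtwisted and is a rational homology sphere.

2) $\widetilde Y$ bounds a Liouville domain $U$ with vanishing Chern classes,
and $H^i(U) \to H^i(\widetilde Y)$ is onto for odd $i<2n-1$.

3) The completion of $U$ has an exact symplectomorphism $\hat\iota$ which is
induced by $\iota$ at infinity.

4) For $n \geq 3$ the reduced homology of $U$ lies in degrees $1$ and $n$.
On $H_1(U)$ the map $\hat\iota$ acts as $-1$, and $H_n(U)$ is spanned by
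Lagrangian spheres.}

{\sl Proof.}

1) The open book is a negative stabilization of the open book with page
$T^{\ast}S^{n-1}$ and monodromy $\sigma_1^5$. Hence it is overtwisted. This
is classical for $n=2$ and is Theorem 1.1 of \cite{CMP} for $n \geq 3$.

The intersection form of $F$ is nondegenerate, so $\partial F$ is a rational
homology sphere. By (\ref{eigen}), the mapping tori of $\varphi$ and
$\varphi^2$ have the homology of a circle. The Mayer--Vietoris sequence now
shows that $Y$ has the homology of $S^{2n-1}$, and that $\widetilde Y$ has
the homology of $\partial(D^{2n-2}\times\Sigma)$.

2) By (\ref{braids}), the boundary loop $\varphi$ extends to a map of the
disc punctured at $z_1,z_2,z_3$ which has a single positive node at $z_0$
and monodromies $\sigma_1,\gamma_1,\gamma_2,\gamma_3$ around
$z_0,\dots,z_3$. Pull this map back to $\Sigma$. The pullback has two nodes,
which we call {\sl outer}, and it has monodromies
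$\delta,\delta,\delta^{-1}$ around the three ramification points.

Choose a disc $\Sigma_0 \subset \Sigma$ which contains the ramification
points and neither outer node. Since $\delta$ is central, the monodromy
around $\partial\Sigma_0$ is $\delta$. Replace the map on $\Sigma_0$ by a
positive map with six nodes, given by the factorization
$\delta = (\sigma_1\sigma_2)^3$. We obtain a positive map $u$ of $\Sigma$,
and we put $U = E(u)$. This is a hypersurface with trivial normal bundle in
$\Sigma \times \C^n$, so its Chern classes vanish. In odd degrees below
$2n-1$ all the cohomology of $\widetilde Y$ comes from $H^1(\Sigma)$, so it
extends to $U$.

3) A factorization of a central element is Hurwitz equivalent to its
conjugate by any product of its factors (see \cite{KK}). Hence
\begin{equation}
\mbox{the factorization $(\sigma_1\sigma_2)^3$ is Hurwitz equivalent to all
its conjugates.}
\label{hurwitz}
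\end{equation}

The maps $u$ and $u\circ\iota$ coincide on $\partial\Sigma$ and have the
same outer nodes. Modulo the centre, the monodromy of each of them outside
its disc, $\Sigma_0$ or $\iota(\Sigma_0)$, extends over that disc and equals
the monodromy pulled back from the unit disc. Move $\iota(\Sigma_0)$ to
$\Sigma_0$ by an isotopy avoiding the outer nodes. The two monodromies
outside $\Sigma_0$ now differ by a homomorphism to the centre. It vanishes
on $\partial\Sigma_0$ and on the meridians of the outer nodes, so it is an
element of $H^1(\Sigma;\Z)$.

Dragging $\Sigma_0$ along a loop changes this element by the class dual to
the loop. The intersection form of $\Sigma$ is unimodular, so we can make
the element zero. After this the two factorizations inside $\Sigma_0$ are
conjugate, and by (\ref{hurwitz}) we can make them equal. Thus $u$ and
$u\circ\iota$ are homotopic through positive maps fixed on $\partial\Sigma$.

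The homotopy identifies the completions of $E(u)$ and $E(u\circ\iota)$ by a
map which is the identity at infinity. Its composition with the isomorphism
$E(u\circ\iota) \to E(u)$ covering $\iota$ is the required map $\hat\iota$.

4) The part $U_0$ of $U$ over $\Sigma_0$ is the Milnor fibre of the
singularity $D_4$. It is homotopy equivalent to a wedge of four
$n$-spheres, and its homology is spanned by Lagrangian vanishing cycles.

Let $\ell_1$ and $\ell_2$ be lifts to $\Sigma$ of simple curves enclosing
$z_1,z_2$ and $z_1,z_3$, with monodromies $\gamma_1\gamma_2$ and
$\gamma_1\gamma_3$ modulo the centre. After an isotopy each of them crosses
$\Sigma_0$ in one arc, and they meet only once, inside $\Sigma_0$. Up to
homotopy, $U$ is obtained from $U_0$ by attaching a copy of
$F \times [0,1]$ along each $\ell_i$ and one $n$-cell for each outer node.
Therefore $H_{\ast}(U,U_0)$ consists of $H_1(\Sigma)$ and of
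$$
H_n(U,U_0) = \bigl(\ell_1 \otimes H_{n-1}(F)\bigr) \oplus
\bigl(\ell_2 \otimes H_{n-1}(F)\bigr) \oplus \Q^2 .
$$
This gives the assertion on degrees. The group $H_1(U) = H_1(\Sigma)$ comes
from the boundary, and $\iota$ acts on it as $-1$.

Take any embedded arc from an outer node to $\partial\Sigma_0$. All
half-twists are conjugate, so by (\ref{hurwitz}) the arc can be prolonged
inside $\Sigma_0$ to a node with the same half-twist. Hence the class of its
thimble in $H_n(U,U_0)$ is the image of a Lagrangian sphere. Arcs disjoint
from $\ell_1 \cup \ell_2$ give the summand $\Q^2$.

Now take one such arc, with vanishing class $v \neq 0$. Prolong it along
$\partial\Sigma_0$ to an end of the outer part of $\ell_i$, and then along
$\ell_i$. This can be done in two ways, one for each end, and both give
embedded arcs. Up to sign, the class of the thimble changes by
$\ell_i \otimes v$ in one case and by $\ell_i \otimes m_i^{-1}v$ in the
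other, where $m_i$ is the monodromy along $\ell_i$. By (\ref{eigen}) and
(\ref{braids}), the vectors $v$ and $m_i^{-1}v$ are independent. Hence
Lagrangian spheres span $H_n(U,U_0)$ and $H_n(U_0)$, and so they span
$H_n(U)$.

Proposition 5 is proved.

\vskip5mm

\begin{center}
{\bf 4. Hypersurfaces in manifolds with concave boundary}
\end{center}

Let $X$ be a compact connected symplectic $2n$-manifold with concave
boundary, prequantized by $L$. Let $h:\partial X \to \C$ be a function such
that on each component either $h=1$, or the component is $Y$ and $h$ is the
function of Section 3. Put $B = h^{-1}(0)$.

{\bf Proposition 6.}
{\sl For all large $k$ there is a section $s$ of $L^k$ which is a positive
constant multiple of $h$ on $\partial X$ and satisfies
$|\bar\partial s| < |\partial s|$ along its zero set $Z$. In particular, $Z$
is a symplectic submanifold. If $h=1$ on all components, then $Z$ is closed
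and the pair $(X,Z)$ is $(n-1)$-connected.}

{\sl Proof.} Take a collar $[1/2,2]\times\partial X$ with the boundary at
$t=1/2$ and $\lambda = t\alpha$. On the copies of $Y$ we take for $\alpha$ a
constant multiple of the form of Section 3. Put $\xi = \ker\alpha$. Choose
a compatible $J$ which on the collar preserves $\xi$, is independent of $t$
on $\xi$, and sends $t\partial_t$ to the Reeb field. Then $dt+i\lambda$ is
complex linear.

Near $B$ the bundle $\xi$ is the sum of the contact structure of
$\partial F$ and a lift of the tangent plane of the disc. Let $J$ preserve
this splitting and be standard on the second summand. Then $h$, extended to
the collar independently of $t$, is holomorphic near $[1/2,2] \times B$.

Put $E = e^{-2\pi k(t-1)}$ and $s_0 = \chi(t)Eh$, where $\chi=1$ for
$t \leq 3/2$ and $\chi=0$ near $t=2$. For $t \leq 3/2$ we have
\begin{equation}
\nabla s_0 = E\,dh - 2\pi k s_0\,(dt+i\lambda).
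\label{nabla}
\end{equation}
Let $s_1$ be given by Proposition 2, where $A$ is the complement of
$\{t<1\}$ and the submanifolds are $X$, $\{1\}\times\partial X$ and
$\{1\}\times B$. Put $s = s_0+s_1$. Near $\partial X$ it equals $s_0$.

In the rescaled metric $dh = O(k^{-1/2})$, and $k(dt+i\lambda)$ has size
$k^{1/2}$. For $t \geq 1+k^{-3/4}$ the section $s_0$ and its derivatives are
smaller than any power of $k$. Since $\bar\partial h$ vanishes near the
zeros of $h$,
\begin{equation}
|\bar\partial s| \leq Ck^{-1/2}(1+|s_0|).
\label{dbar}
\end{equation}

We claim that for some $c>0$ and all large $k$
\begin{equation}
|s|+|\nabla s| \geq c \ \ \mbox{on $X$}.
\label{lower}
\end{equation}
Otherwise there are points $x_k$, for a sequence of values of $k$, at which
$s$ and $\nabla s$ tend to zero. By the transversality of $s_1$ on $A$,
these points lie in the region $t \leq 1+k^{-3/4}$. The derivative
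$\nabla s_0$ is bounded at $x_k$. Evaluating (\ref{nabla}) on $\partial_t$,
we get $|s_0| = O(k^{-1/2})$, and so $s_1(x_k) \to 0$. After passing to a
subsequence there are two cases.

{\sl Case 1: $k^{-1/2}E \to 0$.} Then $t \geq 1-O(k^{-1}\log k)$, so the
rescaled distance from $x_k$ to $\{1\}\times\partial X$ tends to zero. By
(\ref{nabla}), $\nabla s_0|_\xi \to 0$, and hence $\nabla s_1|_\xi \to 0$.
Since $\nabla^2s_1$ is bounded, $s_1$ and $\nabla s_1|_\xi$ also tend to zero
at the nearest points of $\{1\}\times\partial X$. But $\xi$ has codimension
one in this hypersurface and the fibre of $L^k$ has real dimension two. This
contradicts the transversality along $\{1\}\times\partial X$.

{\sl Case 2: $k^{-1/2}E$ is bounded away from zero.} Then
$|h| = O(k^{-1})$, so $x_k$ is close to $[1/2,2]\times B$, where
$dh|_\xi \neq 0$. Since $\nabla s_0|_\xi = E\,dh|_\xi$ is bounded,
$E = O(k^{1/2})$. Hence $|t-1| = O(k^{-1}\log k)$, and the rescaled distance
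from $x_k$ to $\{1\}\times B$ tends to zero. On $\xi \cap \ker dh$ the
derivative $\nabla s_0$ vanishes, so $\nabla s_1$ tends to zero there. Along
$B$ this subspace has codimension one in $TB$. As in Case 1, this
contradicts the transversality along $\{1\}\times B$.

Thus (\ref{lower}) holds. On $Z$ we have $|s_0| = |s_1| \leq C$, so
(\ref{dbar}) and (\ref{lower}) give $|\bar\partial s| < |\partial s|$.

Now let $h=1$. Then $\bar\partial s$ and $\nabla\bar\partial s$ are
$O(k^{-1/2})$ everywhere, and Donaldson's proof of the Lefschetz theorem
applies. Indeed, put $\psi = -\log|s|$. At a critical point of $\psi$ we
have $|\partial s| = |\bar\partial s|$, so $\nabla s = O(k^{-1/2})$ and
$|s| \geq c/2$. Therefore at this point
$$
-d(d\psi\circ J) = 2\pi k\omega + 2\,d\Im(\bar\partial s/s)
= 2\pi k\omega + O(k^{-1/2}).
$$
So the Hessian of $\psi$ has positive trace on every complex line, and after
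a small perturbation $\psi$ is a Morse function with indices at most $n$. It
is constant on $\partial X$, increases inwards from there, and tends to
$+\infty$ at $Z$. Hence $X$ is obtained from a neighbourhood of $Z$ by
attaching handles of index at least $n$. The proposition is proved.

{\bf Proposition 7.}
{\sl Let $k=2l$ and $\widetilde X = \{y \in L^l : y^2=s\}$. Then
$\widetilde X$ has an $\iota$-invariant symplectic form with concave
boundary and is prequantized by the pullback of $L$. Its boundary consists,
equivariantly, of a copy of $\widetilde Y$ over each component with
$h \neq 1$ and of two copies of each component with $h=1$. Stably,
\begin{equation}
T\widetilde X \oplus L^{2l} = TX \oplus L^l .
\label{tangent}
\end{equation}}

{\sl Proof.} On the total space of $L^l$ put $\beta = \Im(\bar y\,\nabla y)$
and $\omega_\varepsilon = \omega+\varepsilon\,d\beta$. For small
$\varepsilon>0$ this form is symplectic on a disc bundle containing
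$\widetilde X$. On $\widetilde X$ the form $\omega^n$ is nonnegative and
vanishes only where $y=0$. There the tangent space is the sum of $TZ$ and
the fibre, and $\omega^{n-1}\wedge d\beta>0$. Hence $\widetilde X$ is a
symplectic submanifold for small $\varepsilon$. Its normal bundle is
$L^{2l}$, which gives (\ref{tangent}).

Add $-2\pi i\varepsilon\beta$ to the connection on the pullback of $L$. Near
the boundary the Liouville form becomes $\lambda+\varepsilon\beta$. On the
boundary it equals
$$
\tfrac12(1-2\pi l\varepsilon|y|^2)\,\alpha + \varepsilon\Im(\bar y\,dy).
$$
The argument used for $\omega_\varepsilon$ shows that for small
$\varepsilon$ this is a contact form, and that it stays contact while the
term with $|y|^2$ is linearly removed. So it is joined to a multiple of
(\ref{contact}) through invariant contact forms. Gray's theorem finishes the
proof.

\vskip5mm

\begin{center}
{\bf 5. Manifolds with overtwisted boundary over a given complex}
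\end{center}

In this section $K$ is any connected finite complex with a base point,
$L \to K$ is a complex line bundle with Chern class $a$, and
$\zeta \in H_{2n}(K)$ satisfies $\langle a^n,\zeta\rangle>0$. We keep the
same letters for the pullbacks of $L$ and $a$. A closed connected symplectic
manifold $V$ with a map to $K$ is called {\sl adapted} if $[\omega]=a$ and
each rational Chern class $c_j(V)$ is a rational multiple of $a^j$.

{\bf A) Models.}

Let $n \geq 2$. Given rational numbers $r_j$ and positive integers $N_j$
with $N_jr_j \in \Z$, let $\B$ be the homotopy fibre of the map
$$
K \times BU \longrightarrow \prod_{0<j<n} K(\Z,2j)
$$
defined by the classes $N_j(c_j-r_ja^j)$. A {\sl $\B$-manifold} is a stably
complex manifold with a lift to $\B$ of the classifying map of its tangent
bundle.

The fibre $\G$ of $\B \to K$ is connected, has finite skeleta, and has no
rational homotopy below degree $2n$. Hence $H_j(\B) \to H_j(K)$ is an
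isomorphism for $j<2n$ and is onto for $j=2n$. Denote by $\B_k$ the circle
bundle of $L^k$ over $\B$. By the theorems of Thom and Serre, the bordism
groups of $\B$-manifolds over $\G$, $\B_k$, $\B$ and the pair $(\B,\B_k)$,
tensored with $\Q$, are the homology groups of these spaces.

A {\sl model} of $\zeta$ is a compact connected $\B$-manifold $X = Q \cup W$
of dimension $2n$ with the following properties.

1) $\partial X$ is a nonempty union of copies of $Y$, regarded as a negative
boundary. It has the stable complex structure of the contact structure and
is mapped to the base point of $K$.

2) $Q$ is the cap, with its own complex structure, over a closed symplectic
manifold $D$ with the bundle $L^k$, for some $k \geq 1$. The manifold $W$ is
connected. The tautological section of $L^k$ extends to a section over $X$
which has no zeros on $W$ and is constant on each component of $\partial X$.

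3) The class of $X$ in $H_{2n}(K)$ is a positive multiple of $\zeta$.

By 2), $W$ is a manifold over $\B_k$. Surgeries over $\B_k$ in the interior
of $W$ transform models into models, and so do connected sums of $W$ with
closed manifolds over $\G$.

Let $\widehat X$ be obtained by attaching a cone to each component of
$\partial X$. It maps to $K$. By Proposition 5 it satisfies rational
Poincar\'e duality and has the same homology as $X$ in degrees up to $2n-2$.

{\bf Proposition 8.}
{\sl If a positive multiple of $a \cap \zeta$ is represented by an adapted
manifold $D_0$, then $\zeta$ has a model for suitable $r_j$ and $N_j$.}

{\sl Proof.} Let $Q_0$ be the cap over $D_0$ with the bundle $L$. For $n=2$
extend the map to $K$, and the nonvanishing section of $L$, over the
additional handle. This is possible because its attaching circle is
contractible. We have $c_j(Q_0) = r_ja^j$ for some $r_j \in \Q$, and the
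Chern classes of $Y$ are torsion. Choose $N_j$ so divisible that $Q_0$ lifts
to $\B$ and $Y$ lifts to $\G$.

Under the Thom isomorphism $H_{2n}(\B,\B_1) = H_{2n-2}(K)$, the class of
$Q_0$ corresponds to that of $D_0$. So it is the image of a class in
$H_{2n}(\B)$ lying over a positive multiple of $\zeta$. Hence there are a
union $Q$ of copies of $Q_0$ and a manifold $W_0$ over $\B_1$ such that
$Q \cup W_0$ is closed and represents a positive multiple of $\zeta$.

Since $H_{2n-1}(\G)=0$, a nonempty union of copies of $Y$ is the negative
boundary of a manifold $W_1$ over $\G$. Let $W$ be the connected sum of all
components of $W_0$ and $W_1$. Then $Q \cup W$ is a model, which proves the
proposition.

{\bf B) Closed manifolds from models.}

{\bf Proposition 9.}
{\sl Let $X = Q \cup W$ be a model with $d(W)=0$. Let $N$ be a possibly empty
Weinstein domain in the interior of $W$ whose stable complex structure is
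that of $W$. Then there are a closed connected symplectic manifold $V$, a
symplectomorphism $\hat\iota$ of $V$ and a map $\pi: V \to \widehat X$ of
degree two such that $\pi\circ\hat\iota = \pi$ and the following holds.

1) The preimage of each cone point is a copy of $U$, on which $\hat\iota$ is
the map of Proposition 5. The preimage of $N$ consists of two copies of $N$.

2) Away from the cone points $\pi$ is a branched double cover with covering
involution $\hat\iota$.

3) $[\omega] = \pi^{\ast}a$.}

{\sl Proof.} The manifold $W \setminus {\rm Int}\,N$ is connected, and its
obstruction $d$ equals $d(W)=0$. By Proposition 1 it is a Liouville
cobordism from $\partial X \cup \partial N$ to $\partial Q$. Hence
$X \setminus {\rm Int}\,N$ is symplectic and is prequantized by $L^k$. Apply
Propositions 6 and 7 to it, with $h=1$ on $\partial N$ and with the function
$h$ of Section 3 on $\partial X$. The double cover is connected because it
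is branched.

Fill its boundary by the parts of the completions of $U$ and $N$ bounded by
the given contact forms. After conjugation by the Liouville flow,
$\hat\iota$ is induced by $\iota$ outside a compact subset of the interior
of $U$. So $\iota$ extends to a symplectomorphism of the resulting closed
manifold $V$, which interchanges the two copies of $N$. The connection on
$L^k$ extends over the fillings by means of their Liouville forms, so
$[\omega] = k\pi^{\ast}a$. It remains to rescale $\omega$, and the
proposition is proved.

{\bf Proposition 10.}
{\sl For every $n \geq 1$ a positive multiple of $\zeta$ is represented by
an adapted manifold. For $n \geq 2$ the class $\zeta$ has a model.}

{\sl Proof.} For $n=1$ take a connected surface with an area form. Let
$n \geq 2$. The induction hypothesis applies to $a \cap \zeta$, so $\zeta$
has a model by Proposition 8. Connected sums with $S^1 \times S^{2n-1}$ and
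$S^2 \times S^{2n-2}$ make $d(W)=0$. Let $V$ be given by Proposition 9 with
$N$ empty.

For $j<n$, by (\ref{tangent}) there is $r \in \Q$ such that $c_j(V)-ra^j$
vanishes on the double cover of $X$. This class also vanishes on the copies
of $U$. By statement 2) of Proposition 5 and the Mayer--Vietoris sequence it
is zero. For $j=n$ there is nothing to check. Hence $V$ is adapted, and the
induction is complete.

{\bf C) Improving a model.}

{\bf Proposition 11.}
{\sl For $n \geq 3$ the class $\zeta$ has a model with $d(W)=0$ and a
Weinstein domain $N \subset W$ as in Proposition 9 such that

1) $H_j(\widehat X) \to H_j(K)$ is an isomorphism for $j<n$ and is onto for
$j=n$;

2) the kernel in degree $n$ is spanned by Lagrangian spheres of $N$ which are
contractible in $K$.}

{\sl Proof.}

{\sl Step 1.} Take any model. By surgeries below the middle dimension make
the map $W \to \B_k$ an $n$-connected one (\cite{Wall}, Theorem 1.2;
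\cite{Kreck}). The Thom isomorphisms for $(X,W)$ and $(\B,\B_k)$ give an
exact sequence
\begin{equation}
H_j(\B_k,W) \longrightarrow H_j(\B,X) \longrightarrow H_{j-2}(\B,D).
\label{thom}
\end{equation}
Suppose that $H_j(\B,D)=0$ for $j \leq c$. This always holds with $c=0$. Then
$H_j(\B,X)=0$ for $j \leq \min(n,c+2)$.

Remove a ball from $W$. By Proposition 3 the rest of $W$ is almost complex.
By \cite{BEM} the new boundary sphere has an overtwisted contact structure
in the induced homotopy class. By Proposition 1, $X$ minus the ball is
symplectic and is prequantized by $L^k$. Proposition 6 with $h=1$ gives a
closed symplectic hypersurface $Z$ such that $(X,Z)$ is $(n-1)$-connected.
Its defining section is constant on the boundary, so it extends over the
ball without zeros.

Thus $X$ is again a model, now with $Z$ in place of $D$, and
$H_j(\B,Z)=0$ for $j \leq \min(n-1,c+2)$. After finitely many repetitions we
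reach $c=n-1$, and we make $W \to \B_k$ an $n$-connected map once more. Now
(\ref{thom}) gives statement 1) and shows that
$H_{n+1}(\B_k,W) \to H_{n+1}(\B,X)$ is onto. By the relative Hurewicz
theorem, the kernel in degree $n$ is spanned by the image of the group
$\Pi = \pi_{n+1}(\B_k,W)$.

{\sl Step 2.} Take connected sums of $W$ with copies of the manifold $P$ of
Lemma 1 and with at least two copies of $S^n \times S^n$. These manifolds
lift to $\G$ and are $(n-1)$-connected, so the conclusions of Step 1 remain
true. Their increments have opposite signs, and one of them is $\pm 1$.
Hence we can achieve $d(W)=0$.

{\sl Step 3.} An element $x \in \Pi$ determines a regular homotopy class of
framed immersions $S^n \to W$. It has a self-intersection $\mu(x)$ in a
quotient of $\Z[\pi_1(W)]$ (\cite{Wall}, Chapter 5; \cite{Kreck}, Section
5). Form the connected sum of this immersion with a small Whitney sphere,
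which is a Lagrangian immersion $S^n \to \C^n$ with one double point, of
sign $\epsilon$.

A neighbourhood of the sum is an immersed disc cotangent bundle of $S^n$
with its standard stable complex structure. Indeed, the structure on the
framed neighbourhood of $x$ extends over $D^{n+1}\times D^n$. So it is the
same as for the trivial sphere in $\C^n$, for which the sum is the Whitney
sphere itself. The sum has self-intersection $\mu(x)+\epsilon$. Call $x$
{\sl good} if this is zero. Since $n \geq 3$, the sum is then regularly
homotopic to an embedding.

Good elements span the image of $\Pi$ in $H_n(X)$. To see this, let
$e_1,e_1'$ and $e_2,e_2'$ be the standard spheres in two of the summands
$S^n \times S^n$. If $x$ has no component in the first summand, then
$\mu(x+e_1+e_1'r) = \mu(x)+r$. So $x+e_1+e_1'r$ is good for a suitable
$r \in \Z[\pi_1(W)]$. For $x = 0$, $e_2$ and $e_2'$ we can take
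$r=-\epsilon$. Subtracting, we find $e_2$ and $e_2'$ in the span of the good
elements. By symmetry the span contains $e_1$ and $e_1'$, and then it
contains every $x$.

Choose finitely many good elements spanning the kernel, and put the
corresponding embedded spheres in general position. A regular neighbourhood
$N$ of their union is a plumbing of disc cotangent bundles. Both signs of an
intersection point occur in symplectic plumbings, so $N$ is a Weinstein
domain in which these spheres are Lagrangian. Its stable complex structure
agrees with that of $W$ on each sphere. Since $N$ is homotopy equivalent to
a wedge of these spheres and circles and $SO/U$ is simply connected, the two
structures agree on $N$.

Proposition 11 is proved.

\vskip5mm

\begin{center}
{\bf 6. Construction of the symplectic manifolds}
\end{center}

{\sl Proof of Theorem 1.}

Multiplying $a$ by a positive integer, we may assume that it is the Chern
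class of a line bundle. Let $\zeta$ be a fundamental class of $K$ with
$\langle a^n,\zeta\rangle>0$. Take $X$ and $N$ from Proposition 11, and $V$,
$\hat\iota$, $\pi$ from Proposition 9. Let $f$ be the composition
$V \to \widehat X \to K$. It has nonzero degree, $[\omega] = f^{\ast}a$, and
$f\circ\hat\iota = f$.

Both $\widehat X$ and $K$ satisfy Poincar\'e duality. Hence statement 1) of
Proposition 11 implies that $H^j(K) \to H^j(\widehat X)$ is an isomorphism
for all $j \neq n$.

Let ${\bf U} \subset V$ be the union of the copies of $U$. Let ${\cal S}$
consist of Lagrangian spheres spanning $H_n({\bf U})$ and of the spheres of
Proposition 11 in both copies of $N$. Flowing backwards along the Liouville
fields, we may assume that all these spheres lie in $V$. They are
contractible in $K$.

{\bf Lemma 2.}
{\sl Let $x \in H^j(V)$ be fixed by $\hat\iota$. If $j=n$, assume also that
$x$ vanishes on the spheres of ${\cal S}$. Then $x \in f^{\ast}H^j(K)$.}

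{\sl Proof of Lemma 2.} We may assume that $j>0$. By statement 4) of
Proposition 5, the restriction of $x$ to ${\bf U}$ is zero. The passage to
the generalized eigenspace of $\hat\iota$ for the eigenvalue $1$ preserves
exact sequences. Hence $x$ comes from this eigenspace in $H^j(V,{\bf U})$.

Collapse each component of ${\bf U}$ to a point. Then $\hat\iota$ becomes an
involution with quotient $\widehat X$. By the transfer, the eigenspace is
the cohomology of $\widehat X$ relative to the cone points. Therefore
$x = \pi^{\ast}x'$ for some $x' \in H^j(\widehat X)$.

For $j \neq n$ the class $x'$ comes from $K$. For $j=n$ it vanishes on the
spheres in $N$, that is, on the kernel of $H_n(\widehat X) \to H_n(K)$. So
it comes from $K$ in this case too, and the lemma is proved.

Let $\Phi = T\hat\iota$ be given by Proposition 4 for the spheres of
${\cal S}$. The map $f$ is homotopic to a map which is constant near any
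given one of these spheres. Hence its homotopy class is preserved by the
twists, and $f\circ\Phi$ is homotopic to $f$. In particular,
$f^{\ast}H^{\ast}(K)$ is fixed by $\Phi$. The twists act trivially in
degrees other than $n$. So by Proposition 4 and Lemma 2 there are no other
fixed classes. Theorem 1 is proved.

{\sl Proof of the main theorem.}

Let $V_\Phi$ be the mapping torus of $\Phi$, with coordinate $\theta_1$ on
the base circle. A homotopy between $f\circ\Phi$ and $f$ gives a map
$V_\Phi \to K \times S^1$ over the circle which equals $f$ on a fibre.

Since $f$ has nonzero degree, $f^{\ast}$ is injective and the Poincar\'e
pairing is nondegenerate on its image. The orthogonal complement of the
image is $\Phi$-invariant, and by Theorem 1 the operator $\Phi^{\ast}-1$ is
invertible on it. Hence $f^{\ast}$ identifies $H^{\ast}(K)$ with both the
kernel and the cokernel of $\Phi^{\ast}-1$. Comparing the Wang sequences, we
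see that $V_\Phi \to K \times S^1$ induces an isomorphism of cohomology
rings. Put $M = V_\Phi \times S^1$, with coordinate $\theta_2$ on the second
circle, and let $g$ be the product map.

The symplectic form of $V$ defines a closed form $\omega_V$ on $V_\Phi$,
whose class agrees with $a$ on the fibre. Therefore
$[\omega_V] = a + [d\theta_1\wedge\kappa]$ for a closed $1$-form $\kappa$ on
$V_\Phi$. The closed form
$$
\omega = \omega_V - d\theta_1\wedge\kappa + d\theta_1\wedge d\theta_2
$$
represents $g^{\ast}(a+\theta)$ and satisfies
$\omega^{n+1} = (n+1)\,\omega_V^n\wedge d\theta_1\wedge d\theta_2 \neq 0$.
The main theorem is proved.

{\sl Proof of the corollaries.}

The algebra $\M$ of Corollary 1 is the minimal model of a simply connected
finite complex $K$ (\cite{Sullivan}), and $g$ induces a quasiisomorphism of
the algebras of rational forms.

For Corollary 2 take for $K$ the connected sum of $\C P^n$ with products
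$S^i \times S^{2n-i}$. If $n$ and $b_n$ are both even, wedge one more
$n$-sphere to the $(2n-1)$-skeleton and add its Whitehead square to the
attaching map of the top cell. This gives the required Betti numbers and
preserves rational Poincar\'e duality.

\vskip5mm

\begin{center}
{\bf 7. Some remarks on the torus factor}
\end{center}

The manifold $M$ is in general not nilpotent. The classes of $V$ which do
not come from $K$ disappear from the cohomology of $M$, but they survive in
an infinite cyclic cover. So the main theorem prescribes the cohomology ring
and the minimal model of the algebra of forms. It does not assert that $M$
is homotopy equivalent to $K \times T^2$, even when $K$ is a manifold.

Simply connected examples are obtained as in \cite{McDuff,BT}. A multiple of
$[\omega]$ is integral, so $M$ embeds symplectically into $\C P^m$ for
$m \geq 2n+3$. The blow up of $\C P^m$ along $M$ is simply connected. If
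$P_K(t)$ is the Poincar\'e polynomial of $K$, then that of the blow up is
exactly
$$
(1+t^2+\dots+t^{2m}) + (t^2+t^4+\dots+t^{2(m-n-2)})\,(1+t)^2P_K(t).
$$

The assumption $n \geq 3$ is essential only for Proposition 11 and for
statement 4) of Proposition 5. For a complex $K$ of formal dimension four the
main theorem applies to $K \times S^2$. We expect that this additional factor
is unnecessary, and we end with two conjectures.

{\bf Conjecture 1.}
{\sl The main theorem holds for $2n=4$.}

{\bf Conjecture 2.}
{\sl If $K$ is simply connected, then the main theorem holds with $S^2$ in
place of $T^2$ and with a simply connected manifold $M$.}

\vskip10mm

\end{document}
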